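\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\S{\Sigma}
\def\T{\mathcal{T}}
\def\Q{\mathcal{Q}}
\def\V{\mathcal{V}}
\def\ML{\mathcal{ML}}
\def\PML{\mathcal{PML}}
\def\D{\mathbb{D}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\l{\lambda}
\def\e{\epsilon}
\def\ddb{i\partial\bar\partial}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Volumes of random Heegaard diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Choose a Heegaard diagram of genus $g\ge2$ uniformly among those with at most $N$ crossings. We show that with asymptotic probability one it describes a hyperbolic $3$-manifold of volume $\frac{5\pi}{3}(g-1)\log N$, with an error of order $\sqrt{\log N}$. The ratio of $\log|H_1|$ to volume converges to an explicit constant, which tends to the Bergeron--Venkatesh constant $1/6\pi$ as the genus grows. We also show that the mapping torus of a typical pseudo-Anosov map has volume asymptotic to $\frac{5\pi}{3}(g-1)$ times its entropy. These results come from an exact identity for renormalized volume on every Teichm\"uller disc.
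\end{abstract}

\tableofcontents

\section{Introduction}

Let $\S$ be a closed oriented surface of genus $g\ge2$. A \emph{cut system} is a collection of $g$ disjoint simple closed curves with connected complement. It determines a handlebody bounded by $\S$ in which the curves bound discs. By a \emph{Heegaard diagram} we mean an ordered pair $(\a,\b)$ of cut systems which together fill $\S$, up to orientation preserving homeomorphism. Its number of \emph{crossings} is the geometric intersection number $i(\a,\b)$, and its two handlebodies form a closed $3$-manifold. There are finitely many diagrams with at most $N$ crossings. Choose one uniformly at random, and call the resulting manifold $M_N$.

W. Thurston \cite{Th} asked for a proof that most manifolds with Heegaard diagrams of a given genus are hyperbolic. Dunfield and Thurston \cite{DT} made the question precise using random walks on the mapping class group, mentioned random diagrams as an alternative, and conjectured that volume grows linearly along the walk. Maher \cite{Ma} proved hyperbolicity for random walks, and Lustig and Moriah \cite{LM} proved it for a notion of genericity based on Lebesgue measure. Experiments of Rivin \cite{Ri} suggested a law of large numbers for the volume, and Viaggi \cite{Vi} proved one. This gives the existence of a growth rate. As far as we know, the rate has not been evaluated for any model of random Heegaard splittings. We evaluate it for diagrams, in every genus.

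\begin{theorem}\label{thm:vol}
Fix $g\ge2$, and let $\omega(N)$ be any function tending to infinity. Then the probability that $M_N$ is hyperbolic, with
\[ \Big|\vol(M_N)-\frac{5\pi}{3}(g-1)\log N\Big|\le\omega(N)\sqrt{\log N}, \]
tends to one as $N\to\infty$.
\end{theorem}

An exact value for the volume can be compared with other invariants. Bergeron and Venkatesh \cite{BV}, L\^e \cite{Le} and L\"uck have conjectured that in suitable towers of covers, the logarithm of the order of the torsion in $H_1$ is asymptotic to $\vol/6\pi$. The same constant governs random manifolds of large genus. Let $c_g$ be the area Siegel--Veech constant of the principal stratum of quadratic differentials in genus $g$.

\begin{theorem}\label{thm:tor}
Fix $g\ge2$. Then $H_1(M_N;\Z)$ is finite with asymptotic probability one, and
\[ \frac{\log|H_1(M_N;\Z)|}{\vol(M_N)}\to\frac1{6\pi}+\frac{\pi c_g}{5(g-1)} \]
in probability as $N\to\infty$.
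\end{theorem}

The constants $c_g$ can be computed \cite{DGZZ}, and Aggarwal \cite{Agg} showed that $c_g\to\frac14$. So the limit is $\frac1{6\pi}+O(1/g)$.

The constant in Theorem \ref{thm:vol} also appears for fibered manifolds. Let $\ell(\phi)$ be the entropy of a pseudo-Anosov map $\phi$, which is the length of the corresponding closed Teichm\"uller geodesic. Kojima and McShane \cite{KM} showed that the mapping torus satisfies $\vol(M_\phi)\le6\pi(g-1)\ell(\phi)$; see also Brock and Bromberg \cite{BB}. A typical map attains exactly $5/18$ of this bound.

\begin{theorem}\label{thm:tori}
Fix $g\ge2$, and let $\phi$ represent a primitive closed orbit of the Teichm\"uller flow, chosen uniformly among those of length at most $R$. Then $\vol(M_\phi)/\ell(\phi)\to\frac{5\pi}3(g-1)$ in probability as $R\to\infty$.
\end{theorem}

All three theorems rest on a statement about a single, arbitrary, flat surface. Let $V_C(X,Y)$ be the volume of the convex core of the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$.

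\begin{theorem}\label{thm:disc}
Let $q$ be a non-zero holomorphic quadratic differential on a closed Riemann surface $X$ of genus at least two, with zeros of orders $d_1,\dots,d_n$, and set
\[ \kappa=\frac1{24}\sum_j\frac{d_j(d_j+4)}{d_j+2}. \]
Let $X_{t,\theta}$ be the point at distance $t$ along the Teichm\"uller ray of $e^{i\theta}q$. Then
\[ \frac1{2\pi}\int_0^{2\pi}V_C(X,X_{t,\theta})\,d\theta=6\pi\kappa t+O(1), \]
the variance of $V_C(X,X_{t,\theta})$ in $\theta$ is $O(1+t)$, and $V_C(X,X_{t,\theta})/t\to6\pi\kappa$ for almost every $\theta$. The implied constants depend on $q$.
\end{theorem}

If the zeros are simple, then $\kappa=\frac5{18}(g-1)$, and $6\pi\kappa$ is the constant
\[ v_g=\frac{5\pi}3(g-1). \]

We point out two things that these results do not do. Harmonic measures of finitely supported random walks are singular with respect to Lebesgue measure \cite{Ga}, and we do not compute Viaggi's constant for such walks. Also, the manifolds $M_N$ are not covers of a fixed manifold, so Theorem \ref{thm:tor} is not a case of the conjectures on towers.

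\subsection{Outline}

A diagram with $N$ crossings is a surface tiled by $N$ squares. It determines a Teichm\"uller geodesic on which the two cut systems become short at times about $\log N$ apart. We estimate the quasi-Fuchsian volume along this segment, and then compare it with the volume of the closed manifold.

Up to a bounded error, $V_C$ is the renormalized volume $V$, which is a potential for the Weil--Petersson metric. On a Teichm\"uller disc we write down a second potential, using the flat metric. The difference of the two is harmonic, which gives
\[ V=6\pi\kappa\log\cosh t+(\text{a harmonic function})+(\text{a small error}). \]
The harmonic function has constant mean on circles, and its fluctuations have size $\sqrt t$. Averaging over Teichm\"uller discs is the method of Kontsevich \cite{Ko}, Forni \cite{Fo}, and Eskin, Kontsevich and Zorich \cite{EKZ} for sums of Lyapunov exponents. The number $\kappa$ is the first term in the formula of \cite{EKZ}, so Theorem \ref{thm:disc} identifies that term as a hyperbolic volume. Renormalized volume was applied to mapping tori in \cite{KM,BB}, and to random walks in \cite{Vi}.

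To pass to closed manifolds, we find a pants decomposition with large twisting near each end of the segment. Drilling out these curves gives a manifold which splits along totally geodesic pairs of pants, and filling them back in changes the volume by a bounded amount. Feller, Sisto and Viaggi \cite{FSV} used such drillings to build model metrics for random splittings. We bound the filling slopes directly, by an area argument in the manner of Agol \cite{Ag} and Lackenby \cite{La}. A counting argument then transfers statements about almost every geodesic to statements about most diagrams.

Section \ref{sec:prelim} collects the results we quote. Theorem \ref{thm:disc} is proved in Section \ref{sec:disc}, and the drilling estimates in Section \ref{sec:drill}. Theorems \ref{thm:vol} and \ref{thm:tor} are proved in Section \ref{sec:diagrams}, and Theorem \ref{thm:tori} in Section \ref{sec:tori}.

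\section{Preliminaries}\label{sec:prelim}

\subsection{Laminations and the Teichm\"uller flow}

Let $G$ be the mapping class group of $\S$, and let $\T$ be Teichm\"uller space, with the metric $d=\frac12\log K$. Set $h=6g-6$. We identify measured foliations with measured laminations, and write $\ML$ for the space of these. The Thurston measure $m$ on $\ML$ is the weak limit of $N^{-h}\sum\delta_{\l/N}$, summed over integral multicurves $\l$. It is $G$-invariant and homogeneous of degree $h$. Mirzakhani \cite{Mi} showed that if the sum is restricted to one $G$-orbit, then the limit is a positive multiple of $m$.

Two laminations \emph{fill} if no non-zero lamination has zero intersection number with both. This is an open condition. A filling pair $(\xi,\eta)$ is the pair of horizontal and vertical foliations of a unique quadratic differential $q(\xi,\eta)$, which has area $i(\xi,\eta)$, and this correspondence is a homeomorphism \cite{GM}. We write $q^h,q^v$ for the foliations of $q$, and $X(q)\in\T$ for its underlying surface. Note that $q(\eta,\xi)=-q(\xi,\eta)$. Let $\Q$ be the space of unit area quadratic differentials over $\T$. The Teichm\"uller flow on $\Q$ is
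\[ a_t\,q(\xi,\eta)=q(e^{-t}\xi,e^t\eta), \]
and $t\mapsto X(a_tq)$ is a unit speed geodesic.

The Masur--Veech probability measure $\nu$ on $\Q/G$ is invariant under rotations, is invariant and ergodic for the flow, and has full support \cite{Mas2,Ve}. Almost every differential has simple zeros, and the lift of $\nu$ to $\Q$ is in the measure class induced by $m\times m$. Almost every $\l\in\ML$ is \emph{uniquely ergodic}, by which we mean that $i(\l,\eta)=0$ only when $\eta$ is a multiple of $\l$. Two rays whose vertical foliations are multiples of the same uniquely ergodic lamination stay a bounded distance apart \cite{Mas1}.

Let $\varphi(t)\to\infty$. We say that a Lipschitz function $F:\T\to\R$ has \emph{drift $c$ with error $\varphi$} if
\[ \frac{F(X(a_tq))-ct}{\varphi(t)}\to0 \]
in measure on $\Q$, for one, and hence every, finite measure in the class of $\nu$. If $\varphi(t)=t$ we just say that $F$ has drift $c$.

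Let $\sigma(q)$ be the length of the shortest saddle connection of $q\in\Q$. A theorem of Eskin and Masur \cite[Theorem 5.2]{EMa}, applied to the orientation double cover, gives
\begin{equation}\label{eq:EM}
\sup_{t\ge0}\int_0^{2\pi}\frac{d\theta}{\sigma(a_t(e^{i\theta}q))}<\infty\qquad\text{for every }q\in\Q.
\end{equation}

\subsection{Renormalized volume}

We write $\rho|dw|$ for the hyperbolic metric on a Riemann surface in a local coordinate $w$, and $dA$ for its area form. Let $V(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$. It is smooth, symmetric and $G$-invariant, it vanishes when $X=Y$, and $|V-V_C|$ is bounded in terms of $g$ \cite{Sch}. Its derivative in $Y$, in the direction of a Beltrami differential $\mu$, is $\operatorname{Re}\int\psi\mu$, where $\psi$ is the Schwarzian derivative comparing the quasi-Fuchsian and Fuchsian projective structures on $Y$, with a suitable sign \cite{TT,KS}. By Nehari's bound $|\psi|\le\frac32\rho^2$, the function $V$ is Lipschitz in each variable for both the Teichm\"uller and the Weil--Petersson metrics.

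Let $(Y_z)$ be a holomorphic family over the unit disc $\D$. Let $\mu_z$ be the harmonic Beltrami differential representing its derivative, and set $\|\mu\|^2=\int|\mu|^2dA$. Then \cite{Mc,TT,KS}
\[ \ddb\,V(X,Y_z)=\tfrac14\|\mu_z\|^2\,i\,dz\wedge d\bar z. \]
As conventions vary, we recall the origin of the constant. Changing $X$ changes $\psi$ by a holomorphic function of $Y$, so the left side does not depend on $X$, and we may take $X=Y_0$. The Ahlfors--Weill formula gives $|\psi|=\frac12|z|\rho^2|\mu_0|$ to first order, and so $V(Y_0,Y_z)=\frac14|z|^2\|\mu_0\|^2+O(|z|^3)$.

On the total space of the family, $\Theta=\ddb\log\rho^2$ is a well defined closed $(1,1)$-form, which restricts to $dA$ on each fiber. Wolpert's formula \cite{Wo} says that the integral of $\Theta\wedge\Theta$ along the fibers is $2\|\mu_z\|^2\,i\,dz\wedge d\bar z$. Therefore
\begin{equation}\label{eq:potential}
\ddb\,V(X,Y_z)=\frac18\int_{Y_z}\Theta\wedge\Theta.
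\end{equation}

\subsection{The Hodge norm}

Each $Y\in\T$ gives a Hodge norm $\|\cdot\|_Y$ on $H_1(\S;\R)$ and on its exterior powers. The logarithm of the norm of a non-zero vector is a Lipschitz function of $Y$. Given $X$ and $Y$, there is a symplectic basis which is orthonormal at $X$ and orthogonal at $Y$, where its vectors have norms $e^{\pm b_i(X,Y)}$, with $b_1\ge\dots\ge b_g\ge0$. The functions $b_i(X,\cdot)$ are Lipschitz, and by Oseledets' theorem their drifts are the Lyapunov exponents $\chi_i$ of the Kontsevich--Zorich cocycle for $\nu$. Trevi\~no \cite{Tr} showed that $\chi_g>0$, and Eskin, Kontsevich and Zorich \cite[Theorem 2]{EKZ} showed that
\begin{equation}\label{eq:EKZ}
\Lambda:=\chi_1+\dots+\chi_g=\frac5{18}(g-1)+\frac{\pi^2}3c_g.
\end{equation}

\subsection{Dehn filling}

Let $M$ be obtained from a finite volume hyperbolic manifold $M^\circ$ by filling slopes of lengths $l_j$ on the boundaries of disjoint cusp neighbourhoods. Suppose that these tori have areas $A_j$. If $M$ is hyperbolic, then $\vol(M)\le\vol(M^\circ)$, by Thurston. We use two lower bounds.

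Hodgson and Kerckhoff \cite[Theorems 1.2 and 5.12]{HK} give a universal constant $\e_0>0$ such that if $\sum A_j/l_j^2\le\e_0$, then $M$ is hyperbolic and
\begin{equation}\label{eq:HK}
\vol(M)\ge\vol(M^\circ)-1.
\end{equation}
Futer, Kalfagianni and Purcell \cite[Theorem 1.1]{FKP} show that if every $l_j$ is at least $L>2\pi$, then $M$ is hyperbolic and
\begin{equation}\label{eq:FKP}
\vol(M)\ge\big(1-(2\pi/L)^2\big)^{3/2}\vol(M^\circ).
\end{equation}

\section{A harmonic function on Teichm\"uller discs}\label{sec:disc}

In this section we prove Theorem \ref{thm:disc}. Let $q$ be a quadratic differential on $Y$ with zeros of orders $d_j$. Near the $j$-th zero there is a coordinate $w$, unique up to a root of unity, in which $q=w^{d_j}dw^2$. Let $\rho_j$ be the density of the hyperbolic metric at the zero in this coordinate. The ratio $u=|q|/\rho^2$ is a function on $Y$, and we define
\[ S(q)=\int_Y\log u\,dA-2\pi\sum_jd_j\log\rho_j. \]
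Multiplying $q$ by a scalar $c$ multiplies $\rho_j$ by $|c|^{-1/(d_j+2)}$. As $\sum d_j=4g-4$, we have $2g-2+\sum d_j/(d_j+2)=12\kappa$, and so
\begin{equation}\label{eq:scale}
S(cq)=S(q)+24\pi\kappa\log|c|.
\end{equation}

Now fix $q\in\Q$, written locally as $d\zeta^2$. For $z\in\D$ let $Y_z$ be the surface with local coordinates $\zeta+z\bar\zeta$, and let $q_z=(d\zeta+z\,d\bar\zeta)^2$. This differential has area $1-|z|^2$, and we write $\hat q_z$ for its rescaling to unit area. The map $z\mapsto Y_z$ is the Teichm\"uller disc of $q$. It is isometric when $\D$ has the metric of curvature $-4$, and we use this metric throughout. If $z=e^{-i\theta}\tanh t$, then $z$ is at distance $t$ from $0$, and $\hat q_z$ is a rotation of $a_t(e^{i\theta}q)$.

\begin{proposition}\label{prop:harmonic}
For any $X\in\T$, the function
\[ f(z)=V(X,Y_z)+\tfrac18S(\hat q_z)-6\pi\kappa\log\cosh t \]
is harmonic on $\D$, where $|z|=\tanh t$.
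\end{proposition}

\begin{proof}
Away from the zeros of $q$, the maps $(\zeta+z\bar\zeta,z)$ are holomorphic charts on the total space $\S\times\D$. Near a zero of order $d$, centre $\zeta$ at the zero, and use the chart $(w,z)$ with
\[ w=\big(\tfrac{d+2}2(\zeta+z\bar\zeta)\big)^{2/(d+2)}, \]
in which $q_z=w^d\,dw^2$. So the $q_z$ form a holomorphic section of the square of the relative canonical bundle. It vanishes to order $d_j$ along holomorphic sections $Z_j=\{w=0\}$, and the restriction of $\Theta$ to $Z_j$ is $2\,\ddb\log\rho_j$.

The Poincar\'e--Lelong formula gives the following equation of currents on the total space:
\[ 2\,\ddb\log u=2\pi\sum_jd_j[Z_j]-2\Theta. \]
Wedge this with the closed form $\Theta$, and integrate along the fibers. We obtain
\[ 2\,\ddb\int_{Y_z}\log u\,dA=4\pi\sum_jd_j\,\ddb\log\rho_j-2\int_{Y_z}\Theta\wedge\Theta, \]
which says that $\int_{Y_z}\Theta\wedge\Theta=-\ddb\,S(q_z)$. By \eqref{eq:potential}, the continuous function $V(X,Y_z)+\frac18S(q_z)$ is therefore harmonic. Finally $1-|z|^2=\cosh^{-2}t$, so \eqref{eq:scale} gives $S(q_z)=S(\hat q_z)-48\pi\kappa\log\cosh t$.
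\end{proof}

We now show that the correction term $S$ is small unless there is a very short saddle connection. Set $D(q)=1+|\log\sigma(q)|$.

\begin{lemma}\label{lem:S}
There is a constant $C$, depending only on $g$, such that $|S(q)|\le CD(q)$ for all $q\in\Q$.
\end{lemma}

\begin{proof}
In this proof $c$ and $C$ denote positive constants depending only on $g$. Write $\sigma=\sigma(q)$, which is bounded above. Every essential closed curve has flat length at least $\sigma$, and hence extremal length at least $\sigma^2$. By the collar lemma, the hyperbolic systole $s$ of $X(q)$ is at least $c\sigma^2$. A unit ball in the universal cover projects to the surface with multiplicity at most $C/s$, and $\int u\,dA=1$. The mean value inequality for holomorphic functions therefore gives
\begin{equation}\label{eq:sup}
u\le C\sigma^{-2}\quad\text{everywhere.}
\end{equation}

There is a number $r\ge1$, depending only on $g$, such that every point lies on an essential loop of hyperbolic length at most $r$. This loop has flat length at least $\sigma$. So for each $x$ in the universal cover there is a point $y\in B(x,r)$ with $u(y)\ge\sigma^2/r^2$. As $\Delta\log u\ge-2$ in the sense of distributions, the mean of $\log u$ over $B(y,2r)$ is at least $\log u(y)-C$. Together with \eqref{eq:sup}, this shows that the integral of $|\log u|$ over $B(y,2r)$, and hence over $B(x,1)$, is at most $CD(q)$. Averaging over $x$ gives $\int|\log u|\,dA\le CD(q)$.

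It remains to bound $\rho_j$. The flat ball of radius $\sigma/2$ about the $j$-th zero is an embedded cone, which contains the disc $|w|<c\sigma^{2/(d_j+2)}$. The Schwarz lemma gives $\log\rho_j\le CD(q)$. In the other direction, lift $q$ to the unit disc with the zero at the origin. Its leading Taylor coefficient has modulus $(2/\rho_j)^{d_j+2}$, which is at most $C\sigma^{-2}$ by \eqref{eq:sup} and Cauchy's estimate. So $\log\rho_j\ge-CD(q)$.
\end{proof}

The fluctuations of the harmonic term are controlled by the following standard estimate. We write $\langle F\rangle_t$ for the mean of a function $F$ on the circle of radius $t$ about $0\in\D$.

\begin{lemma}\label{lem:L2}
If $f$ is harmonic on $\D$ and $\langle|\nabla f|^2\rangle_t\le A$ for all $t$, then $\langle(f-f(0))^2\rangle_t\le At$.
\end{lemma}

\begin{proof}
We may assume that $f(0)=0$. By Green's formula, the derivative of $\langle f^2\rangle_t$ is the integral of $\Delta f^2=2|\nabla f|^2$ over the disc of radius $t$, divided by the length of its boundary. The ratio of area to length is $\frac12\tanh t$, so the derivative is at most $A$.
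\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
We may scale $q$ to have unit area, and replace $V_C$ by $V$. The functions $V(X,Y_z)$, $\log\cosh t$ and $D(\hat q_z)$ are Lipschitz on $\D$. By Lemma \ref{lem:S}, the oscillation of $f$ on the unit ball about $z$ is at most $CD(\hat q_z)$. As $f$ is harmonic, it follows that $|\nabla f(z)|\le C'D(\hat q_z)$.

By \eqref{eq:EM}, the means $\langle D(\hat q_z)^2\rangle_t$ are bounded. So $\langle S(\hat q_z)^2\rangle_t$ is bounded, and Lemma \ref{lem:L2} applies to $f$. Using $\langle f\rangle_t=f(0)$ and $\log\cosh t=t+O(1)$, we obtain
\begin{equation}\label{eq:moments}
\langle V\rangle_t=6\pi\kappa t+O(1),\qquad\langle(V-6\pi\kappa t)^2\rangle_t=O(1+t).
\end{equation}
Chebyshev's inequality and the Borel--Cantelli lemma show that $V/t\to6\pi\kappa$ along the sequence $t=k^2$, for almost every $\theta$. As $V$ is Lipschitz, the limit holds along all $t$.
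\end{proof}

For a cut system $\a$, let $v_\a\in\bigwedge^gH_1(\S;\R)$ be the wedge product of its curves, which is defined up to sign.

\begin{corollary}\label{cor:drift}
For any $X\in\T$, the function $V(X,\cdot)$ has drift $v_g$ with error $\varphi$, whenever $\varphi(t)/\sqrt t\to\infty$. The function $Y\mapsto\log\|v_\a\|_Y$ has drift $\Lambda$.
\end{corollary}

\begin{proof}
Almost every $q$ has simple zeros, and for each $q$ the difference between $V(X,\cdot)$ and $V(X(q),\cdot)$ is bounded. So \eqref{eq:moments} gives convergence in measure on almost every circle $\{e^{i\theta}q\}$. The first statement follows, as $\nu$ is rotation invariant.

Call $v=x_1\wedge\dots\wedge x_g$ Lagrangian if the $x_i$ are a basis of a Lagrangian subspace. Then $\|v\|_Y$ is a fixed multiple of $|\det(\int_{x_i}\omega_j)|$, where the $\omega_j$ are an orthonormal basis of holomorphic $1$-forms on $Y$. So if $v$ and $v'$ are Lagrangian, then $\|v\|_Y/\|v'\|_Y$ is the modulus of a non-vanishing holomorphic function of $Y$. Its logarithm is harmonic and Lipschitz on each Teichm\"uller disc, and has drift zero by Lemma \ref{lem:L2}.

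Choose Lagrangian vectors $v^1,\dots,v^k$ which form a basis for the span of all Lagrangian vectors. The norm on $\bigwedge^g$ is expanded from $X$ to $Y$ by at most $\exp\sum b_i(X,Y)$, and this is attained by a Lagrangian vector. So $\max_j\log\|v^j\|_Y$ differs from $\sum b_i(X,Y)$ by a bounded amount, and has drift $\Lambda$. Hence $\log\|v\|_Y$ has drift $\Lambda$ for every Lagrangian $v$.
\end{proof}

\section{Drilling pants decompositions}\label{sec:drill}

By a \emph{piece} we mean a handlebody, or a product $\S\times[0,1]$, with a pants decomposition $P$ on each boundary component. The \emph{test curves} for a boundary component are the meridians in the first case, that is, the essential simple closed curves which bound discs. In the second case they are the pants curves on the opposite component. We require that every test curve meets every curve of $P$.

An essential annulus in a handlebody is disjoint from some meridian, so a piece is an acylindrical pared manifold. By Thurston's hyperbolization theorem, removing the pants curves gives a finite volume hyperbolic manifold $W$ with rank one cusps, whose boundary consists of totally geodesic thrice-punctured spheres. We write $W(P,P')$ for a product piece. We first compare its volume with $V$, using the doubling argument of Bonahon and Otal \cite{BO}.

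\begin{lemma}\label{lem:product}
For each $B$ there is a constant $C=C(g,B)$ such that if $P$ and $P'$ have hyperbolic length at most $B$ on $X$ and $Y$ respectively, then $|\vol W(P,P')-V(X,Y)|\le C$.
\end{lemma}

\begin{proof}
Double $W(P,P')$ along its boundary. On each cusp, take the slope obtained by doubling an arc which crosses the cusp annulus, and perform orbifold filling of order $k$. For large $k$ the result is hyperbolic. As $k\to\infty$ its volume tends to $2\vol W(P,P')$, and the lengths of the core curves tend to zero. By rigidity the reflection is realized by an isometry. The quotient is a copy of $\S\times[0,1]$ whose boundary is totally geodesic, except for dihedral angles $\pi/k$ along $P$ and $P'$. It is therefore the convex core of a quasi-Fuchsian manifold, with conformal boundary $X_k\sqcup\overline{Y_k}$ say, and $V_C(X_k,Y_k)\to\vol W(P,P')$.

By Sullivan's theorem \cite{EpM}, the lengths of $P$ on $X_k$ and of $P'$ on $Y_k$ tend to zero. The set of surfaces on which a given pants decomposition has length at most $B$ has bounded Weil--Petersson diameter \cite{Br}. The lemma follows, as $V$ is Weil--Petersson Lipschitz and $V-V_C$ is bounded.
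\end{proof}

Suppose that a closed manifold $M$ is cut into pieces by disjoint copies of $\S$, each carrying a pants decomposition. Let $M^\circ$ be the complement of all the pants curves. The hyperbolic pieces glue together to give the complete hyperbolic metric on $M^\circ$, so their volumes add.

For each pants curve $\g$, choose the cusp neighbourhood on whose boundary $\g$ has length one. These neighbourhoods are embedded and disjoint, by the Shimizu--Leutbecher lemma. We refer to the slope whose filling gives back $M$ as the \emph{filling slope}, and write $l_\g$ for its length. It crosses $\g$ once, so the area $A_\g$ of the cusp torus satisfies
\begin{equation}\label{eq:area}
A_\g\le l_\g.
\end{equation}

We now set up an estimate for $l_\g$. In a piece $W$, the cusp torus of $\g$ meets $W$ in a flat annulus of circumference one. These annuli and the truncated geodesic pairs of pants form a copy of $\S$. Let $c$ be a simple closed curve meeting $P$ minimally. Straighten its arcs in the pairs of pants to truncated complete geodesics, and its arcs in the annuli to Euclidean segments. For a crossing $x$ of $c$ with $\g$, let $s_W(x)$ be the signed displacement of the corresponding segment in the direction of $\g$.

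We shall use two properties of $s_W$. First, let $W$ and $W'$ be the pieces on the two sides of $P$. The two segments for $x$ have the same endpoints, and together they form the filling slope. So
\begin{equation}\label{eq:slope}
l_\g\ge|s_W(x)-s_{W'}(x)|.
\end{equation}
Secondly, let $x$ and $x'$ be crossings of $\g$ with curves $c$ and $c'$, and let $d_\g$ denote distance in the annular subsurface projection to $\g$. Then there is a universal constant $C_0$ such that
\begin{equation}\label{eq:twist}
|s_W(x)-s_W(x')|\ge d_\g(c,c')-C_0.
\end{equation}
Indeed, in the annular cover, each segment is continued at each end by an arc perpendicular to the boundary of the flat annulus, which leads into a half-plane that the curve never leaves. So, up to homotopy, the two lifts cross a bounded number of times outside the flat annulus.

\begin{lemma}\label{lem:area}
For each boundary component of a piece $W$, with pants decomposition $P$, there is a test curve $c$ such that
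\[ \sum_{x\in c\cap P}|s_W(x)|\le\pi\,i(c,P). \]
\end{lemma}

\begin{proof}
The universal cover of $W$ is a convex subset of $\mathbb H^3$, bounded by planes. The cusp neighbourhoods lift to disjoint open horoballs. Applying the Shimizu--Leutbecher lemma to the double of $W$ shows that each horoball misses every boundary plane which does not contain its centre.

Suppose first that the piece is a handlebody $H$. The boundary of its universal cover is a planar surface. Fix a hyperbolic metric on $\S$ in which $P$ is geodesic. Among essential loops in the planar surface, choose one with the fewest crossings with the preimage of $P$, and among those a shortest one. The usual exchange argument shows that it is embedded and disjoint from its translates. So it is a lift of a meridian $c$. It crosses each lift of a curve of $P$ at most once, for otherwise we could cut it along that lift into two loops with fewer crossings, one of them essential.

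Hence the $n=i(c,P)$ crossings $x_1,\dots,x_n$ determine distinct parabolic points $p_1,\dots,p_n$, and the straightened arcs of $c$ join consecutive points. Span this closed chain by $n-2$ ideal triangles. Intrinsically they form a convex ideal polygon $\Pi\subset\mathbb H^2$, with a $1$-Lipschitz map $\psi$ to the universal cover of $W$.

Let $B_i$ be the horoball at $p_i$. Let $B_i'\subset\mathbb H^2$ be the horoball at the corresponding vertex of $\Pi$, chosen so that the two Busemann functions agree on the triangles at that vertex. As $\Pi$ is convex and $\psi$ is $1$-Lipschitz, $\psi(B_i'\cap\Pi)\subset B_i$. So the sets $B_i'\cap\Pi$ are disjoint.

A side of $\Pi$ which does not end at $p_i$ misses $B_i'$. This is clear if its boundary plane does not contain $p_i$. Otherwise it holds because the side projects to a simple geodesic in a thrice-punctured sphere, which can only enter a cusp neighbourhood of length one by running straight out of the cusp. Therefore $B_i'\cap\Pi$ is the full sector between the two sides at $p_i$. The area of a sector equals its horocyclic width. This width is at least the distance along $\partial B_i$ between the images of the two sides, which is at least $|s_W(x_i)|$. As $\Pi$ has area $\pi(n-2)$, the inequality follows.

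Now suppose that $W=W(P,P')$, and let $c$ be any curve of $P'$. A lift of $c$ crosses distinct lifts of curves of $P$, which give distinct parabolic points $p_i$, for $i\in\Z$. The element $c$ is parabolic, fixes a further point $p$, and takes $p_i$ to $p_{i+n}$. The triangles $(p,p_i,p_{i+1})$ form a convex polygon whose quotient by $c$ has area $\pi n$. The same argument applies to the sectors at the $p_i$.
\end{proof}

We say that a curve $c$ is \emph{$\delta$-horizontal} at $q$ if $i(c,q^h)\le\delta\,i(c,q^v)$, and \emph{$\delta$-vertical} if $i(c,q^v)\le\delta\,i(c,q^h)$. We now find an open set of differentials which forces long filling slopes.

\begin{proposition}\label{prop:long}
For each $L$ there are $\delta>0$, a pants decomposition $P$, a differential $q_*\in\Q$ with uniquely ergodic foliations, and a relatively compact open neighbourhood $\V$ of $q_*$, such that the following hold for all $q\in\V$.
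\begin{enumerate}
\item Every curve which is $\delta$-horizontal or $\delta$-vertical at $q$ meets every curve of $P$.
\item Suppose two pieces are glued along $P$, the test curves of one are $\delta$-horizontal at $q$, and the test curves of the other are $\delta$-vertical at $q$. Then $l_\g\ge L$ for all $\g\in P$.
\item For all sufficiently large $t$, independently of $q$, the curves of $P$ are $\delta$-horizontal at $a_tq$ and $\delta$-vertical at $a_{-t}q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix any $P$, and a uniquely ergodic lamination $\xi$. There are an open neighbourhood $U$ of $\xi$ in $\PML$ and a constant $A$ with the following properties, for each $\g\in P$. Every curve $c\in U$ has $i(c,\g)\ge i(c,P)/A>0$, and the curves in $U$ have annular projections to $\g$ of diameter at most $A$. The second property holds because any Hausdorff limit of curves converging to $\xi$ contains the support of $\xi$.

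Let $\tau$ be the product of the Dehn twists about the curves of $P$, and set $U'=\tau^kU$. The curves in $U'$ also satisfy $i(c,\g)\ge i(c,P)/A>0$. Choose $k$ so large that
\[ d_\g(c,c')\ge L+2\pi A+C_0\qquad\text{for all curves }c\in U,\ c'\in U',\ \g\in P, \]
and so that $U$ and $U'$ are disjoint. Then $\xi$ and $\tau^k\xi$ fill. Let $q_*$ be the rescaling of $q(\xi,\tau^k\xi)$ to unit area.

If $q_n\to q_*$, and $c_n$ is $\frac1n$-horizontal at $q_n$, then any projective limit of the $c_n$ has zero intersection number with $\xi$, and so equals $\xi$. The same holds for vertical curves and $\tau^k\xi$. So we may choose $\V$ and $\delta$ such that, at each $q\in\V$, the $\delta$-horizontal curves lie in $U$ and the $\delta$-vertical curves lie in $U'$. This gives (1). After shrinking $\V$, the numbers $i(\g,q^h)$ and $i(\g,q^v)$ are bounded away from zero and infinity, which gives (3).

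For (2), let $c\in U$ and $c'\in U'$ be the test curves given by Lemma \ref{lem:area} for the two pieces $W$ and $W'$. At least a proportion $1/A$ of their crossings with $P$ lie on $\g$. So they have crossings $x$ and $x'$ with $\g$ such that $|s_W(x)|$ and $|s_{W'}(x')|$ are at most $\pi A$. By \eqref{eq:slope}, and \eqref{eq:twist} applied in $W'$,
\[ l_\g\ge|s_{W'}(x)-s_{W'}(x')|-2\pi A\ge d_\g(c,c')-C_0-2\pi A\ge L.\qedhere \]
\end{proof}

The proposition is equivariant, and its conclusions are unchanged when $q$ is replaced by $-q$. So they hold for the pants decomposition $wP$ whenever $w\in G$ and $\pm q\in w\V$.

\section{Volumes of random Heegaard diagrams}\label{sec:diagrams}

Fix a cut system $\a$ and a basepoint $X\in\T$. The group $G$ acts transitively on cut systems, so every diagram has a representative $(\a,\b)$. Let $\ML(\a)$ be the open set of laminations which fill with $\a$. It has full measure. For $\l\in\ML(\a)$ set
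\[ q_t(\l)=q\Big(e^{-t}\a,\ \frac{e^t\l}{i(\a,\l)}\Big),\qquad X_t(\l)=X(q_t(\l)). \]
These depend only on the projective class of $\l$.

For a diagram $(\a,\b)$ we write $T=\log i(\a,\b)$. If $\b=u\a$ with $u\in G$, then the \emph{reversed} diagram $(\b,\a)$ is represented by $(\a,u^{-1}\a)$, and
\begin{equation}\label{eq:reverse}
q_t(u^{-1}\a)=-u^{-1}q_{T-t}(\b).
\end{equation}
Reversal preserves the uniform distribution on diagrams with at most $N$ crossings.

We first show that random diagrams avoid sets of small measure.

\begin{lemma}\label{lem:tight}
The number of diagrams with at most $N$ crossings is at least $cN^h$ for some $c>0$ and all large $N$. Let $\mathcal U\subset\ML(\a)$ be open and of full measure, and let $\e>0$. Then there is a compact set $\Omega\subset\mathcal U$ such that, for large $N$, all but a proportion $\e$ of these diagrams have a representative $(\a,\b)$ with $\b\in N\Omega$.
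\end{lemma}

\begin{proof}
The stabilizer of $\a$ acts properly on $\ML(\a)$, as $\l\mapsto X_0(\l)$ is continuous and equivariant. The lower bound follows by applying Mirzakhani's theorem to a relatively compact open subset of $\ML(\a)$ on which $i(\a,\cdot)<1$.

A differential with horizontal foliation $\a$ consists of $g$ cylinders of height one, glued along a metric ribbon graph. Up to the stabilizer of $\a$, it is determined by one of finitely many combinatorial types, the edge lengths, and a twist in each cylinder between zero and the circumference. For each type, the differentials of area at most one form a bounded polytope. The polytope has dimension at most $h$, as it is locally embedded in $\ML(\a)$. If $i(\a,\b)\le N$, then $q(\a,\b/N)$ is a point of one of these polytopes with coordinates in $\frac1N\Z$.

At most $C\eta N^h+CN^{h-1}$ such points have an edge of length less than $\eta$. The points of the polytopes with all edge lengths at least $\eta$ give a compact set $\Omega_0\subset\ML(\a)$. The set $\Omega_0\setminus\mathcal U$ is compact and null, so it has an open neighbourhood $O$ whose closure is compact and has measure less than $\eta$. By the definition of $m$, for large $N$ there are at most $\eta N^h$ integral points in $NO$. Take $\Omega=\Omega_0\setminus O$, with $\eta$ sufficiently small.
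\end{proof}

For a compact set $\Omega\subset\ML(\a)$, let $\mathcal B_N(\Omega)$ be the set of cut systems $\b\in N\Omega$ which can be written as $u\a$ with $u^{-1}\a\in N\Omega$. With $\Omega$ as in Lemma \ref{lem:tight}, all but a proportion $2\e$ of the diagrams have a representative in $\mathcal B_N(\Omega)$. For these, $T=\log N+O(1)$, and $X_0(\b)$ is a bounded distance from $X$. By \eqref{eq:reverse}, $X_T(\b)$ is a bounded distance from $uX$. Here and below, the bounds may depend on $\Omega$.

We now transfer drifts from almost every geodesic to most diagrams.

\begin{lemma}\label{lem:transfer}
Let $F$ have drift $c$ with error $\varphi$, and let $\e>0$. Then the number of $\b\in\mathcal B_N(\Omega)$ with
\begin{equation}\label{eq:bad}
|F(X_T(\b))-c\log N|>\e\,\varphi(\log N)
\end{equation}
is $o(N^h)$.
\end{lemma}

\begin{proof}
For almost every $q\in\Q$, the rays $X(a_tq)$ and $X_t(q^v)$ stay a bounded distance apart. The measure class of $\nu$ projects to the class of $m$ on $\PML$. So $(F(X_t(\l))-ct)/\varphi(t)$ tends to zero in measure on each compact subset of $\ML$.

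Choose a compact neighbourhood $B$ of $\a$ in $\ML$, each point of which fills with each point of $\Omega$. Let $\b=u\a\in\mathcal B_N(\Omega)$, with $\xi=u^{-1}\a/N\in\Omega$. If $\l=u\eta$ with $\eta\in B$, then
\[ q_{\log N}(\l)=u\,q\big(\xi,\ \eta/i(\xi,\eta)\big). \]
As $\xi$ and $\eta$ range over compact sets, $X_{\log N}(\l)$ is a bounded distance from $uX$, and hence from $X_T(\b)$. This has two consequences. First, each $\l$ lies in $uB$ for only boundedly many of these elements $u$, as $G$ acts properly on $\T$. Secondly, if $\b$ satisfies \eqref{eq:bad} and $N$ is large, then every $\l\in uB$ satisfies
\begin{equation}\label{eq:bad2}
|F(X_{\log N}(\l))-c\log N|>\tfrac\e2\,\varphi(\log N).
\end{equation}

We have $d(X,uX)\le\log N+O(1)$, so the laminations in $uB$ have extremal length $O(N^2)$ on $X$. Hence $uB\subset NE$ for a fixed compact set $E\subset\ML$. Let $E_N$ be the subset of $E$ on which \eqref{eq:bad2} holds, so that $m(E_N)\to0$. Each $\b$ satisfying \eqref{eq:bad} gives a subset $uB$ of $NE_N$ of measure $m(B)>0$, and these subsets overlap with bounded multiplicity. So there are $O(N^hm(E_N))$ such $\b$.
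\end{proof}

Choose $L$ with $(6g-6)/L\le\e_0$, and let $\delta$, $P$, $q_*$ and $\V$ be given by Proposition \ref{prop:long}. Let $H_\a$ be the handlebody determined by $\a$. We now find a pants decomposition to drill near this handlebody.

\begin{lemma}\label{lem:end}
For almost every $\l\in\ML(\a)$ there are $s>0$, $w\in G$ and a neighbourhood $O$ of $\l$, such that for all $\l'\in O$ we have $q_s(\l')\in w\V$, and every meridian of $H_\a$ is $\delta$-horizontal at $q_s(\l')$.
\end{lemma}

\begin{proof}
The closure of the set of meridians in $\PML$ has measure zero, by Kerckhoff \cite{Ke} and Gadre's appendix to \cite{LM}. So we may assume that $\l$ is uniquely ergodic and lies outside this closure. By compactness, $i(c,\a)/i(c,\l')$ is bounded over all meridians $c$ and all $\l'$ near $\l$. The statement about meridians therefore holds for all sufficiently large $s$.

By ergodicity, we may also assume that $\l/i(\a,\l)$ is the vertical foliation of some $q'\in\Q$ whose forward orbit is dense in $\Q/G$. Choose $t_n\to\infty$ and $w_n\in G$ such that $q_n'=w_n^{-1}a_{t_n}q'$ converges to $q_*$. The differential $w_n^{-1}q_{t_n}(\l)$ has the same vertical foliation as $q_n'$. Its horizontal foliation $\eta_n=e^{-t_n}w_n^{-1}\a$ satisfies
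\[ i(\eta_n,(q_n')^v)=1,\qquad i(\eta_n,(q_n')^h)=e^{-2t_n}i(\a,(q')^h)\to0. \]
As the foliations of $q_*$ fill, the $\eta_n$ are bounded. As $q_*^h$ is uniquely ergodic, they converge to $q_*^h$. So $w_n^{-1}q_{t_n}(\l)\to q_*$. Take $s=t_n$ and $w=w_n$ for a large $n$, and use the fact that $\V$ is open.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
Let $\mathcal U$ be the union of the open sets given by Lemma \ref{lem:end}. Given $\e>0$, choose $\Omega\subset\mathcal U$ as in Lemma \ref{lem:tight}, and cover it by finitely many of these open sets. This gives a finite list of pairs $(s,w)$.

Let $\b=u\a\in\mathcal B_N(\Omega)$, and let $M$ be the manifold of the diagram $(\a,\b)$. There is a pair $(s,w)$ in the list such that $q_s(\b)\in w\V$, and the meridians of $H_\a$ are $\delta$-horizontal at $q_s(\b)$. Apply the same statement to the reversed diagram, and use \eqref{eq:reverse}. This gives a pair $(s',w')$ in the list such that $-q_{T-s'}(\b)\in uw'\V$, and the meridians of $H_\b$ are $\delta$-vertical at $q_{T-s'}(\b)$.

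Set $P_1=wP$ and $P_2=uw'P$. If $N$ is large, then Proposition \ref{prop:long}(3) shows that the curves of $P_2$ are $\delta$-vertical at $q_s(\b)$, and those of $P_1$ are $\delta$-horizontal at $q_{T-s'}(\b)$. Place $P_1$ and $P_2$ on parallel copies of the Heegaard surface, with $P_1$ nearer to $H_\a$. By Proposition \ref{prop:long}(1) they cut $M$ into three pieces, and by Proposition \ref{prop:long}(2) all $6g-6$ filling slopes have length at least $L$. By \eqref{eq:area},
\[ \sum_\g A_\g/l_\g^2\le(6g-6)/L\le\e_0. \]
So $M$ is hyperbolic, and $\vol(M)=\vol(M^\circ)+O(1)$ by \eqref{eq:HK}.

The two handlebody pieces belong to a finite list, up to homeomorphism, so their volumes are bounded. The pants decompositions $P_1$ and $P_2$ have bounded length on $X_s(\b)$ and $X_{T-s'}(\b)$ respectively. Lemma \ref{lem:product} and the Lipschitz property of $V$ now give
\[ \vol(M)=V(X,X_T(\b))+O(1). \]
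Choose $\varphi$ with $\varphi(t)/\sqrt t\to\infty$ and $\varphi(\log N)=\omega(N)\sqrt{\log N}$. By Corollary \ref{cor:drift} and Lemma \ref{lem:transfer}, the inequality in the theorem holds for all but $o(N^h)$ elements of $\mathcal B_N(\Omega)$. There are at least $cN^h$ diagrams, so it fails with probability at most $2\e+o(1)$. As $\e$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tor}]
If the determinant of algebraic intersection numbers $|v_\a\wedge v_\b|$ is non-zero, then it is the order of $H_1(M;\Z)$. By Theorem \ref{thm:vol} and \eqref{eq:EKZ}, it suffices to show that this determinant is $N^{\Lambda+o(1)}$ with asymptotic probability one.

Let $\b\in\mathcal B_N(\Omega)$, and write $Z=X_T(\b)$. The norms $\|v_\a\|_X$ and $\|v_\b\|_Z$ are bounded. Apply Lemma \ref{lem:transfer} to the functions $b_i(X,\cdot)$, and to $\log\|v_\a\|$ for both the diagram and its reverse. After discarding $o(N^h)$ diagrams,
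\[ b_i(X,Z)=(\chi_i+o(1))\log N,\qquad\|v_\a\|_Z=N^{\Lambda+o(1)},\qquad\|v_\b\|_X=N^{\Lambda+o(1)}. \]

Take a symplectic basis which is orthonormal at $X$ and orthogonal at $Z$. Let $(e_I)$ be the induced basis of $\bigwedge^g$, and let $I^c$ be the index set complementary to $I$, so that $\|e_I\|_Z\|e_{I^c}\|_Z=1$. One basis vector $e_J$ has $\|e_J\|_Z=N^{\Lambda+o(1)}$, and all the others have norm at most $N^{\Lambda-2\chi_g+o(1)}$ at $Z$.

Write $v_\a=\sum x_Ie_I$ and $v_\b=\sum y_Ie_I$. The two bounded norms give $x_I=O(1)$ and $y_{I^c}=O(\|e_I\|_Z)$. As $\chi_g>0$, the two large norms then force $|x_J|=N^{o(1)}$ and $|y_{J^c}|=N^{\Lambda+o(1)}$. In the sum $v_\a\wedge v_\b=\sum\pm x_Iy_{I^c}$, the term $I=J$ has size $N^{\Lambda+o(1)}$, and all other terms have size at most $N^{\Lambda-2\chi_g+o(1)}$. This completes the proof.
\end{proof}

\section{Volumes of random mapping tori}\label{sec:tori}

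Eskin and Mirzakhani \cite{EMi} showed that the number of closed orbits of length at most $R$ is asymptotic to $e^{hR}/hR$. In particular, all but a vanishing proportion have length $(1-o(1))R$. Hamenst\"adt \cite{Ha} showed that these orbits equidistribute with respect to $\nu$. So for any open set $O\subset\Q/G$, the expected proportion of time that a random closed orbit spends in $O$ has lower limit at least $\nu(O)$. We use this to cut a typical mapping torus into product pieces of known volume.

\begin{proof}[Proof of Theorem \ref{thm:tori}]
Fix a small $\e>0$. Choose $L$ so that the factor in \eqref{eq:FKP} is at least $1-\e$, and take $P$ and $\V$ from Proposition \ref{prop:long}. Given $T>0$, call $q$ \emph{good} if
\[ |V(X(q),X(a_Tq))-v_gT|<\e T, \]
and $a_sq\in G\V$ for some $s\in(0,\e T)$. The good differentials form an open subset of $\Q/G$. By Corollary \ref{cor:drift} and ergodicity, its measure exceeds $1-\e^2$ for large $T$. Fix such a $T$, large also compared with the constants which depend on $\V$. For large $R$, with probability at least $1-3\e$, a random closed orbit has length $\ell\ge T/\e$ and is good for a proportion at least $1-\e$ of the time.

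Lift such an orbit to a flow line $q_t$ in $\Q$, with $\phi q_t=q_{t+\ell}$. Let $k=\lfloor\ell/T\rfloor$. By averaging over the starting point, we may assume that $q_{jT}$ is good for at least $(1-\e)k$ of the integers $0\le j<k$. For each such $j$, choose $s_j\in(jT,(j+\e)T)$ and $w_j\in G$ with $q_{s_j}\in w_j\V$. Regard $M_\phi$ as the quotient of $\S\times\R$ by $(x,t)\mapsto(\phi x,t+\ell)$, and drill out $w_jP$ at height $s_j$.

Consecutive heights differ by at least $(1-\e)T$. By Proposition \ref{prop:long}, these levels cut $M_\phi$ into product pieces, and every filling slope has length at least $L$. So
\[ (1-\e)\vol(M_\phi^\circ)\le\vol(M_\phi)\le\vol(M_\phi^\circ). \]
By Lemma \ref{lem:product} and the Lipschitz property of $V$, a piece between two consecutive good integers has volume $(v_g+O(\e))T$. Each of the remaining pieces has volume at most a constant times its height, and their total height is $O(\e\ell)$. As $T$ is large, these implied constants depend only on $g$. Adding the volumes gives $\vol(M_\phi)=(v_g+O(\e))\ell$, as required.
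\end{proof}

\end{document}
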